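\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremNN}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\def\pf{\noindent{\textit{Proof.} }}
\def\qed{\hfill{q.e.d.}\smallskip\smallskip}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\Ya}{{\mathcal Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Stable hypersurfaces and conformal infinity]{Stable constant mean curvature hypersurfaces of the hyperbolic space and conformal infinities of zero Yamabe type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge 3$. We prove that, for every $H>1$ close enough to $1$, the hyperbolic space $\HH^{n+1}$ contains a complete, non-compact, properly embedded and stable hypersurface of constant mean curvature $H$. This answers in the negative the hyperbolic version of a question of M. do Carmo, in particular in $\HH^4$. We also construct, for $H=1$, hypersurfaces other than horospheres which minimize the functional $A-nV$ under all compactly supported perturbations. The examples cover hypersurfaces lying near infinity in hyperbolic manifolds whose conformal infinity has zero, or almost zero, Yamabe invariant.
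\end{abstract}

\maketitle

\section{Introduction}

We will be concerned with two-sided hypersurfaces $\Sigma$ of constant mean curvature $H$ in the hyperbolic space $\HH^{n+1}$. The mean curvature is the average of the principal curvatures, so that geodesic spheres have $H>1$ and horospheres have $H=1$. These hypersurfaces are the critical points of $A-nHV$, where $A$ is the area and $V$ the enclosed volume. If $S$ denotes the shape operator, $\Sigma$ is called {\em stable} when
\begin{equation}\label{Q}
Q(\psi)=\int_\Sigma\Big(|\nabla\psi|^2-(|S|^2-n)\psi^2\Big)\ge 0
\qquad\text{for all }\psi\in C_c^\infty(\Sigma).
\end{equation}
No volume constraint is imposed on $\psi$. Thus a stable hypersurface has index zero, and it is also stable for volume preserving variations.

M. do Carmo \cite{dC} asked whether a complete non-compact stable hypersurface of constant mean curvature in the Euclidean space must be minimal. In the hyperbolic space, the corresponding question is whether such a hypersurface must have $H\le 1$. A. da Silveira \cite{Si} proved that this holds in $\HH^3$, and that equality characterizes the horospheres. For $\HH^4$ the problem is raised in O. Chodosh's notes \cite{Cho}, and all the partial results known to us support a positive answer. X. Cheng \cite{Che} (see also \cite{ENR}) excluded $H^2>\frac{10}{9}$, and Q. Deng \cite{D} lowered this bound to $\frac{64}{63}$. More recently, H. Hong \cite{Ho} excluded every $H>1$ when $\Sigma$ has finite topology. In higher dimensions an elementary computation provides stable tubes with $H>1$, but it gives nothing in $\HH^4$ or in $\HH^6$ (see Example \ref{tubes}).

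In this paper we settle the question in every dimension (see Theorem \ref{main}), namely

\begin{theoremNN}
For each $n\ge 3$ there is $h_n>1$ such that, for every $H\in[1,h_n)$, the space $\HH^{n+1}$ contains a complete, connected, non-compact, properly embedded and stable hypersurface of constant mean curvature $H$. It is simply connected, has infinitely many ends, and a Schottky group acts cocompactly on it. For $H=1$, it bounds a domain which minimizes $A-nV$ under all compactly supported perturbations.
\end{theoremNN}

Hence the topological assumption in Hong's theorem cannot be removed. We also show that examples with $H>1$ and finite topology exist exactly when $n\ge 4$ (see Corollary \ref{finite}).

The method comes from the work of O. Hijazi, S. Montiel and S. Raulot \cite{HMR}. For a class of asymptotically hyperbolic manifolds, they proved that the inequality $A\ge nV$ holds for all compact domains if and only if the conformal infinity has non-negative Yamabe invariant. Their proof has two ingredients. First, the Yamabe type decides on which side of $1$ the mean curvature of the hypersurfaces near infinity lies. Second, the logarithm of a positive eigenfunction provides a bounded vector field with large divergence (this step relies on J. Lee \cite{L} and on an argument of G. Carron). We use both ingredients in the borderline case of zero Yamabe invariant. There the mean curvature exceeds $1$ only at the next order, so the potential in (\ref{Q}) is very small. An eigenfunction on the domain of discontinuity then yields a vector field which overcomes this potential, and which we extend to a calibration of $\HH^{n+1}$.

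Some other ideas are borrowed as well. The description of hypersurfaces by conformal metrics goes back to C. Epstein \cite{E} (see also \cite{EGM}). Hypersurfaces of constant mean curvature near infinity were obtained from metrics of constant scalar curvature by R. Mazzeo and F. Pacard \cite{MP}, and Proposition \ref{existence} is a version of their construction. That an unstable closed surface may have a stable covering is known from an example of R. Schoen (see \cite{MPR}). Finally, we recall a recent preprint, for which we cannot give a precise reference, showing that some rotational hypersurfaces with $H=1$ are stable when $n\ge3$. So for $H=1$ we claim only the minimizing property as new.

\section{Convex cocompact hyperbolic manifolds}

From now on $n\ge 3$. Let $\Gamma$ be a discrete torsion-free group of isometries of $\HH^{n+1}$, with domain of discontinuity $\Omega\subset\Sp^n$. Its critical exponent $\delta(\Gamma)$ is the exponential growth rate of its orbits. We suppose that $\Omega\ne\emptyset$ and that $\Gamma$ is {\em convex cocompact}, which means that
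$$
\overline M=(\HH^{n+1}\cup\Omega)/\Gamma
$$
is compact. The hyperbolic metric of the interior $M$ is then conformally compact, and its conformal infinity is $N=\Omega/\Gamma$ with the conformal class induced by the sphere. The limit set has Hausdorff dimension $\delta(\Gamma)$, so $\Omega$ is connected whenever $\delta(\Gamma)<n-1$.

We also suppose that $\Gamma$ is {\em non-elementary}. It then contains a free group of rank two and is not amenable. The sign of the Yamabe invariant $\Ya$ of $N$ is given by the following result.

\begin{theorem}[\cite{SY,N}]\label{SYN}
If $\Gamma$ is non-elementary and convex cocompact and $\Omega$ is connected, then $\Ya$ has the same sign as $\frac{n-2}{2}-\delta(\Gamma)$. In particular, one of them vanishes if and only if the other does.
\end{theorem}

We will need to deform the group. By a {\em family} we mean a fixed compact manifold $\overline M$, with boundary $N$ and defining function $\rho$, together with complete hyperbolic metrics $g_\tau$ on $M$. Here $\tau$ runs over an open interval, and $\rho^2g_\tau$ is required to extend to a metric on $\overline M$ which is smooth jointly in $\tau$ and in the point. We write $\gamma^\tau$ for the restriction of this metric to $N$, and $\Gamma_\tau$ for the holonomy group.

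The boundary $\widehat N$ of the universal cover of $\overline M$ is a normal covering of $N$ with group $\pi_1(M)$. For each $\tau$ it is identified with the domain of discontinuity of $\Gamma_\tau$. A single group is regarded as a constant family.

For a metric $\gamma$ on $N$ with scalar curvature $R_\gamma$, let
$$
P=\frac1{n-2}\Big({\rm Ric}_\gamma-\frac{R_\gamma}{2(n-1)}\,{\rm Id}\Big),
\qquad \Tr P=\frac{R_\gamma}{2(n-1)},
$$
be its Schouten endomorphism. For a hyperbolic metric, the expansion at infinity has only three terms.

\begin{lemma}[{\cite[Lemma 5.2]{GL}, \cite[Chapter 7]{FG}}]\label{collar}
Let $\gamma=e^{2\phi}\gamma^\tau$ be smooth, let $r$ be the geodesic defining function associated with $\gamma$, and put $s=r^2/2$. There is a collar $(0,s_0)\times N$ of the infinity of $M$ on which
\begin{equation}\label{normal}
g_\tau=\frac{ds^2}{4s^2}+\frac{\gamma_s}{2s},\qquad
\gamma_s=\gamma\big((1-sP)\,\cdot\,,(1-sP)\,\cdot\,\big).
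\end{equation}
The same $s_0$ can be used for all $\tau$ in a compact interval and all $\phi$ in a bounded subset of $C^5(N)$.
\end{lemma}

The last assertion follows from the construction of $r$. It solves a non-characteristic first order equation with Cauchy datum given by $\phi$. The time during which the characteristics and the gradient lines exist and do not cross is therefore bounded below in terms of these norms.

The unit normal to the level sets of $s$ pointing towards infinity is $\nu=-2s\,\partial_s$. If $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $P$, then (\ref{normal}) shows that the principal curvatures of the level sets are $(1+s\lambda_i)/(1-s\lambda_i)$. Consequently their mean curvature $H_s$ and their shape operator satisfy
\begin{align}
nH_s=\dv\nu&=n+2sF_s,\qquad F_s:=\Tr\big(P(1-sP)^{-1}\big),\label{Hs}\\
|S|^2-n&=4s\,\Tr\big(P(1-sP)^{-2}\big).\label{potential}
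\end{align}
Formula (\ref{Hs}) is the exact form, in constant curvature, of the expansion of the mean curvature used in \cite{HMR}.

We next apply the second ingredient of \cite{HMR} to the covering $\widehat N$. Metrics on $N$ and their lifts are denoted by the same letter.

\begin{lemma}\label{field}
Assume that $\widehat N$ is connected and that $\pi_1(M)$ is not amenable. Let $\gamma_*$ be a smooth metric on $N$. There are a constant $c>0$ and a smooth vector field $Y$ on $\widehat N$ such that, for every metric $\gamma'$ on $N$ which is sufficiently $C^1$-close to $\gamma_*$,
\begin{equation}\label{Y}
|Y|_{\gamma'}\le 1,\qquad \dv_{\gamma'}Y\ge c.
\end{equation}
In particular, the bottom of the spectrum of $(\widehat N,\gamma')$ is at least $c^2/4$.
\end{lemma}

\pf
By Brooks' theorem \cite{Br}, the bottom of the spectrum of a normal covering of a closed manifold vanishes only if the covering group is amenable. So the bottom $\lambda$ of the spectrum of $(\widehat N,\gamma_*)$ is positive. There is a positive function $v$ on $\widehat N$ with $\Delta v=-\lambda v$ (see \cite{FS}). Since the geometry is bounded, the gradient estimate of \cite{CY} gives $|\nabla\log v|\le C$ for some $C>0$. The field $Y=-\frac1{2C}\nabla\log v$ then satisfies
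$$
|Y|_{\gamma_*}\le\frac12,\qquad
\dv_{\gamma_*}Y=\frac{\lambda+|\nabla\log v|^2}{2C}\ge\frac{\lambda}{2C}=:2c.
$$
If $e^f$ is the ratio of the volume elements of $\gamma'$ and $\gamma_*$, we have $\dv_{\gamma'}Y=\dv_{\gamma_*}Y+Yf$. This proves (\ref{Y}). Finally, for $\psi\in C_c^\infty(\widehat N)$, an integration by parts gives
$$
c\int\psi^2\le\int\psi^2\dv_{\gamma'}Y\le 2\|\psi\|_{L^2}\|\nabla\psi\|_{L^2}.
$$
\qed

\section{Constant mean curvature hypersurfaces near infinity}\label{cmc}

In this section we fix a family of non-elementary groups, with $\widehat N$ connected, and a parameter $\tau_0$ such that
$$
\Ya(N,[\gamma^{\tau_0}])=0.
$$
The first eigenfunction of the conformal Laplacian gives a scalar-flat metric in this conformal class. After changing $\rho$, we may assume that $\gamma_*:=\gamma^{\tau_0}$ is itself scalar-flat. We fix $\alpha\in(0,1)$.

\begin{proposition}\label{existence}
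For $(\tau,\eps)$ near $(\tau_0,0)$ there are $\phi(\tau,\eps)\in C^\infty(N)$ and $\eta(\tau,\eps)\in\mathbb R$ with the following properties. They vanish at $(\tau_0,0)$ and depend continuously on $(\tau,\eps)$, the former in $C^{5,\alpha}(N)$. The metric $\gamma=e^{2\phi}\gamma^\tau$ satisfies
\begin{equation}\label{equation}
F_\eps\equiv\eta.
\end{equation}
Moreover, $\eta(\tau,0)$ has the sign of $\Ya(N,[\gamma^\tau])$, and $\eta(\tau_0,\eps)>0$ for $\eps>0$.
\end{proposition}

\pf
Consider the map
$$
(\tau,\eps,\phi,\eta)\longmapsto \Tr\big(P(1-\eps P)^{-1}\big)-\eta\ \in C^{3,\alpha}(N),
$$
where $P$ belongs to $e^{2\phi}\gamma^\tau$ and $\phi\in C^{5,\alpha}(N)$ has zero mean with respect to $\gamma_*$. It is smooth near $(\tau_0,0,0,0)$ and vanishes at that point. For $(\tau,\eps)=(\tau_0,0)$ it equals
$$
-e^{-2\phi}\Big(\Delta_{\gamma_*}\phi+\frac{n-2}{2}|\nabla\phi|^2_{\gamma_*}\Big)-\eta.
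$$
Its differential with respect to $(\phi,\eta)$ is thus $(\dot\phi,\dot\eta)\mapsto-\Delta_{\gamma_*}\dot\phi-\dot\eta$, which is an isomorphism because $N$ is connected. The implicit function theorem provides $\phi$ and $\eta$. The equation is elliptic at these solutions, so $\phi$ is smooth.

When $\eps=0$, the metric $\gamma$ has constant scalar curvature $2(n-1)\eta$. This gives the sign of $\eta(\tau,0)$.

Now take $\tau=\tau_0$ and $\eps>0$, and write $\gamma=u^{4/(n-2)}\gamma_*$. Since $\gamma_*$ is scalar-flat,
$$
u^{\frac{n+2}{n-2}}\Tr P=-\frac2{n-2}\Delta_{\gamma_*}u.
$$
On the other hand, (\ref{equation}) reads $\eta=\Tr P+\eps\Tr\big(P^2(1-\eps P)^{-1}\big)$. Integrating, we get
$$
\eta\int_Nu^{\frac{n+2}{n-2}}\,dv_{\gamma_*}
=\eps\int_N\Tr\big(P^2(1-\eps P)^{-1}\big)\,u^{\frac{n+2}{n-2}}\,dv_{\gamma_*}.
$$
Hence $\eta>0$ unless $P\equiv0$. In the latter case the conformally flat metric $\gamma$ would be flat, and $\pi_1(N)$ would be virtually abelian by Bieberbach's theorem. This is impossible, because $\pi_1(N)$ surjects onto the non-amenable group of the connected covering $\widehat N\to N$.
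\qed

Let $Y$ and $c$ be given by Lemma \ref{field}. We shrink the neighborhood of $(\tau_0,0)$ and choose $s_0>0$ and $C_0>0$ so that, for all the metrics $\gamma$ of Proposition \ref{existence}, Lemma \ref{collar} holds on $(0,s_0)\times N$ and
\begin{equation}\label{uniform}
|Y|_{\gamma_s}\le1,\qquad\dv_{\gamma_s}Y\ge c,\qquad|\partial_sF_s|\le C_0
\qquad(0\le s<s_0).
\end{equation}
This is possible because $\gamma_s\to\gamma_*$ in $C^1$ as $(\tau,\eps,s)\to(\tau_0,0,0)$, while $P$ stays bounded.

The preimage of the collar in the universal cover $\HH^{n+1}$ of $(M,g_\tau)$ is $(0,s_0)\times\widehat N$. For $0<\eps<s_0$ we set
$$
\Sigma_{\tau,\eps}=\{\eps\}\times\widehat N,\qquad
D_{\tau,\eps}=\HH^{n+1}\setminus\big((0,\eps]\times\widehat N\big).
$$
The hypersurface $\Sigma_{\tau,\eps}=\partial D_{\tau,\eps}$ is the full preimage of a closed embedded hypersurface of $M$. So it is complete and properly embedded, and $\Gamma_\tau$ acts cocompactly on it. It is connected and non-compact, being diffeomorphic to $\widehat N$. By (\ref{Hs}) and (\ref{equation}), its mean curvature is the constant
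\begin{equation}\label{H}
H=1+\frac{2\eps}{n}\,\eta(\tau,\eps).
\end{equation}

\begin{proposition}\label{stable}
If $\eps>0$ and $(\tau,\eps)$ is close enough to $(\tau_0,0)$, then $\Sigma=\Sigma_{\tau,\eps}$ is stable. More precisely,
$$
Q(\psi)\ge\frac{c^2\eps}{4}\int_\Sigma\psi^2\qquad\text{for all }\psi\in C_c^\infty(\Sigma).
$$
\end{proposition}

\pf
The metric induced on $\Sigma$ is $\gamma_\eps/(2\eps)$. By (\ref{uniform}) and Lemma \ref{field},
$$
\int_\Sigma|\nabla\psi|^2\ge\frac{c^2\eps}{2}\int_\Sigma\psi^2.
$$
As $(\tau,\eps)\to(\tau_0,0)$, the function $\Tr\big(P(1-\eps P)^{-2}\big)$ converges uniformly to $R_{\gamma_*}/(2(n-1))=0$. When it is at most $c^2/16$, formula (\ref{potential}) gives $|S|^2-n\le c^2\eps/4$, and the result follows.
\qed

\begin{corollary}\label{critical}
Let $\Gamma$ be a torsion-free, non-elementary, convex cocompact group of isometries of $\HH^{n+1}$ with $\delta(\Gamma)=\frac{n-2}2$. For every $H>1$ close enough to $1$, there is a complete, properly embedded, $\Gamma$-invariant and stable hypersurface of constant mean curvature $H$ which is diffeomorphic to $\Omega$.
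\end{corollary}

\pf
The domain $\Omega$ is connected, and $\Ya=0$ by Theorem \ref{SYN}. We apply the two propositions to the constant family. The number (\ref{H}) is greater than $1$, depends continuously on $\eps$, and tends to $1$ as $\eps\to0$. So it takes every value in some interval $(1,h)$.
\qed

\section{Some examples}

We now exhibit groups to which the previous section applies.

\begin{example}\label{schottky}
Fix a small $a>0$ and a maximal set of points $p_1,\dots,p_\ell\in\Sp^n$ with mutual distances at least $3a$. The balls of radius $3a$ about these points cover the sphere, so $\ell\ge c_na^{-n}$ for some $c_n>0$.

For $0<\tau<3a/2$, the closed caps of radius $\tau$ centered at the $p_i$ are disjoint. Their boundaries span $\ell$ hyperplanes of $\HH^{n+1}$, and the reflections in these hyperplanes generate a discrete free product of $\ell$ groups of order two. Let $\Gamma_\tau$ be the subgroup formed by the words of even length. It is a Schottky group of rank $\ell-1$. Its domain of discontinuity is the complement of a Cantor set, and is made of copies of the sphere minus the caps, glued along $(n-1)$-spheres according to a tree. Since $n\ge3$, it is connected and simply connected, and it has infinitely many ends.

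The manifold $(\HH^{n+1}\cup\Omega_\tau)/\Gamma_\tau$ is the double, along the hyperplanes, of the part of the closed ball lying outside the $\ell$ half-spaces. As $\tau$ varies, these manifolds are the fibers of a proper submersion onto $(0,3a/2)$, which is also a submersion along the boundary. By Ehresmann's theorem they form a family in our sense.

We estimate the critical exponent. Each reflection moves the center $o$ of the ball by $2\log\cot(\tau/2)$. Let $d_\tau$ be the least distance between two of the hyperplanes. There are $\ell(\ell-1)^{k-1}$ reduced words of length $k$. By the triangle inequality, each of them moves $o$ by at most $2k\log\cot(\tau/2)$. It moves $o$ by at least $(k-1)d_\tau$, since the segment from $o$ to its image crosses $k$ translates of the hyperplanes. Passing to a subgroup of index two does not change the growth rate, and so
$$
\frac{\log(\ell-1)}{2\log\cot(\tau/2)}\le\delta(\Gamma_\tau)\le\frac{\log(\ell-1)}{d_\tau}.
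$$
For $\tau=a$, the lower bound is at least $\frac n2-o(1)$ as $a\to0$. We fix $a$ so that $\delta(\Gamma_a)>\frac{n-2}2$. With $a$ fixed, $d_\tau\to\infty$ as $\tau\to0$, and so $\delta(\Gamma_\tau)\to0$.

By Theorem \ref{SYN}, the invariant $\Ya(N,[\gamma^\tau])$ is positive for small $\tau$ and negative for $\tau=a$. It has the sign of the first eigenvalue of the conformal Laplacian of $\gamma^\tau$, which is continuous in $\tau$. Therefore
$$
\tau_0=\inf\{\tau\ :\ \Ya(N,[\gamma^\tau])<0\}
$$
belongs to $(0,a)$, the Yamabe invariant vanishes at $\tau_0$, and it is negative at some parameters $\tau_1>\tau_0$ arbitrarily close to $\tau_0$.
\end{example}

\begin{example}\label{qf}
Let $n=5$. Consider the quasi-Fuchsian groups of $\HH^3$ uniformizing a closed surface of genus two. They form a connected space, on which $\delta$ is continuous. The exponent equals $1$ at the Fuchsian groups, and it tends to $2$ along a sequence converging to a degenerate group (see \cite{BJ}). So one of these groups has $\delta=\frac32$.

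Let this group act on $\HH^6\supset\HH^3$, trivially in the normal directions. It remains convex cocompact, with exponent $\frac32=\frac{n-2}2$, and its limit set is a Jordan curve in $\Sp^2\subset\Sp^5$. By the Schoenflies theorem, a homeomorphism of $\Sp^2$ carries this curve to a round circle. This homeomorphism extends to the join $\Sp^5=\Sp^2*\Sp^2$. Hence $\Omega$ is homeomorphic to $\Sp^5\setminus\Sp^1\cong{\mathbb R}^2\times\Sp^3$.
\end{example}

\begin{example}\label{tubes}
For comparison we include an elementary computation, for which no novelty is claimed. The tube of radius $t$ about a totally geodesic $\HH^k\subset\HH^{n+1}$, $1\le k\le n-1$, is the product $\HH^k\times\Sp^{n-k}$, with the factors scaled by $\cosh t$ and $\sinh t$. Its principal curvatures are $\tanh t$ and $y=\coth t$, with multiplicities $k$ and $n-k$. Thus
$$
nH-n=\frac{(y-1)\big((n-k)y-k\big)}{y},\qquad
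|S|^2-n=\frac{(n-k)y^2-k}{\cosh^2t}.
$$
The bottom of its spectrum is $(k-1)^2/(4\cosh^2t)$. So the tube is stable and has $H>1$ exactly when
$$
\max\Big\{1,\frac k{n-k}\Big\}<y\le\frac{k+1}{2\sqrt{n-k}}.
$$
For $k=\lceil n/2\rceil$, this interval is non-empty if $n=4$ or $n\ge6$. If $n=3$ or $n=5$, it is empty for every $k$.
\end{example}

\section{Stable and minimizing hypersurfaces of $\HH^{n+1}$}

In this section we show that the hypersurfaces $\Sigma_{\tau,\eps}$ are calibrated, and then we prove the main result. For a set $E$ of locally finite perimeter and an open ball $U\subset\HH^{n+1}$, put
$$
{\mathcal A}_H(E;U)=A(\partial^*E\cap U)-nH\,V(E\cap U),
$$
where $\partial^*E$ is the reduced boundary. We keep the assumptions and the notation of Section \ref{cmc}.

\begin{proposition}\label{calibration}
Fix $L>0$. Suppose that $\eps>0$ and that $(\tau,\eps)$ is close enough to $(\tau_0,0)$. Let $D=D_{\tau,\eps}$ and let $H$ be given by (\ref{H}). If $E$ is contained in the $L$-neighborhood of $D$ and $E\triangle D$ is relatively compact in $U$, then
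$$
{\mathcal A}_H(E;U)\ge{\mathcal A}_H(D;U),
$$
with equality only if $E\triangle D$ has measure zero. When $H=1$, the set $E$ need not lie in the $L$-neighborhood of $D$.
\end{proposition}

\pf
We will construct a locally Lipschitz vector field $X$ on $\HH^{n+1}$ such that
\begin{itemize}
\item[(i)] $|X|\le1$, and $X=\nu$ along $\partial D$;
\item[(ii)] $\dv X<nH$ almost everywhere in $D$;
\item[(iii)] $\dv X>nH$ on $\{e^{-2L}\eps\le s<\eps\}$, and on all of $\{s<\eps\}$ if $H=1$.
\end{itemize}
This is enough. Indeed, $\frac12\log s$ has unit gradient, so the $L$-neighborhood of $D$ does not meet $\{s<e^{-2L}\eps\}$. By (i) and the divergence theorem,
$$
A(\partial^*E\cap U)-A(\partial D\cap U)\ge\int(\chi_E-\chi_D)\dv X.
$$
Using (ii) and (iii), we conclude that
$$
{\mathcal A}_H(E;U)-{\mathcal A}_H(D;U)\ge\int_{E\triangle D}|\dv X-nH|.
$$

To define $X$, we introduce the following functions of $x=s/\eps$:
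$$
\theta=\frac{1-x}{1+x},\qquad w=(1+x)^{1/4},\qquad
B=\theta\Big(2-n+\frac{x}{2(1+x)}\Big)-\frac{8x}{(1+x)^2}.
$$
As $x\to\infty$ we have $B\to n-\frac52\ge\frac12$. So there is $x_0\ge2$ such that $B\ge\frac14$ on $[x_0,\infty)$. Let $C_1$ be the maximum of $w|B|$ on $[0,x_0]$ and put $b=c/(2C_1)$. These constants do not depend on $(\tau,\eps)$. Finally, set
$$
m(s)=b^2s\,w\,\theta^2.
$$
A direct computation gives
\begin{equation}\label{m}
2s\,m'-nm=b^2s\,w\,\theta B.
\end{equation}

For small $\eps$ we have $m\le\frac12$ on $\{x\le x_0\}$. On $\{x\ge1\}$ the function $m$ increases to infinity, so it takes the value $1$ at a unique point $s_*$. For $2\eps\le s\le s_*$ we have $x\ge w^4/2$ and $\theta^2\ge\frac19$, and hence $b^2\eps w^5\le18$. It follows that
\begin{equation}\label{small}
s+\eps=\eps w^4=O(\eps^{1/5})\qquad\text{on }(0,s_*].
\end{equation}
In particular $s_*<s_0$ when $\eps$ is small. We regard $Y$ as a field tangent to the level sets of $s$ and define
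$$
X=(1-m)\big(\nu+2bs\,\theta\,Y\big)\qquad\text{on }(0,s_*]\times\widehat N,
$$
and $X=0$ on the rest of $\HH^{n+1}$. This field is locally Lipschitz.

At $s=\eps$ we have $\theta=m=0$, and so $X=\nu$. By (\ref{normal}) and (\ref{uniform}), and because $m\ge b^2s\theta^2$,
$$
|X|^2\le(1-m)^2(1+2b^2s\theta^2)\le e^{-2m+2b^2s\theta^2}\le1.
$$
This proves (i).

Where $X$ has been set equal to zero, we have $\dv X=0<nH$. On $\{s<s_*\}$, formulas (\ref{normal}) and (\ref{Hs}) give
$$
\dv X=2s\,m'+(1-m)\big(n+2sF_s+2bs\,\theta\dv_{\gamma_s}Y\big).
$$
We subtract $nH=n+2\eps\eta$ and use (\ref{m}). For $s\ne\eps$ this yields
\begin{equation}\label{div}
\dv X-nH=s\,\theta\Big(b^2wB+2b(1-m)\dv_{\gamma_s}Y+{\mathcal E}\Big),
\end{equation}
where
$$
{\mathcal E}=2(1-m)\,\frac{F_s-\eta}{\theta}-2\eta\Big(1+\frac1x+\frac m\theta\Big).
$$

The sum of the first two terms in the parenthesis of (\ref{div}) has a positive lower bound independent of $(\tau,\eps)$. Indeed, for $x\le x_0$ it is at least $-b^2C_1+bc=bc/2$, and for $x\ge x_0$ it is at least $b^2/4$.

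It remains to estimate $\mathcal E$. Since $F_\eps=\eta$, (\ref{uniform}) gives
$$
|F_s-\eta|\le C_0|s-\eps|=C_0(s+\eps)|\theta|.
$$
Moreover $|m/\theta|\le3$ on $(0,s_*]$ for small $\eps$. This follows from $m\le1$ and $|\theta|\ge\frac13$ when $x\ge2$, and from $m/\theta=O(\eps)$ when $x\le2$. By (\ref{small}),
$$
|{\mathcal E}|\le O(\eps^{1/5})+2|\eta|\Big(4+\frac1x\Big).
$$
Now $\eta\to0$ as $(\tau,\eps)\to(\tau_0,0)$, so $\mathcal E$ tends to zero uniformly on $\{x\ge e^{-2L}\}$. If $H=1$, then $\eta=0$ and the restriction on $x$ is unnecessary. In these regions $\dv X-nH$ has the sign of $\theta$, which is the sign of $\eps-s$. This proves (ii) and (iii).
\qed

We can now state and prove the main result.

\begin{theorem}\label{main}
Let $n\ge3$ and $L>0$. There is $h>1$ such that, for every $H\in[1,h)$, there is a domain $D\subset\HH^{n+1}$ whose boundary $\Sigma$ has the following properties.
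\begin{enumerate}
\item It is a complete, connected, properly embedded smooth hypersurface of constant mean curvature $H$. It is simply connected, has infinitely many ends, and a Schottky group acts cocompactly on it.
\item There is $\kappa>0$ such that $Q(\psi)\ge\kappa\int_\Sigma\psi^2$ for all $\psi\in C_c^\infty(\Sigma)$.
\item The domain $D$ minimizes $A-nHV$ among its compactly supported perturbations contained in its $L$-neighborhood. If $H=1$, it minimizes among all its compactly supported perturbations.
\end{enumerate}
\end{theorem}

\pf
Take the family and the parameter $\tau_0$ of Example \ref{schottky}. Choose $\tau_1>\tau_0$ with $\Ya(N,[\gamma^{\tau_1}])<0$, and $\eps_1>0$, so that Propositions \ref{existence}, \ref{stable} and \ref{calibration} apply on $[\tau_0,\tau_1]\times(0,\eps_1]$. Every hypersurface $\Sigma_{\tau,\eps}$ in this range has the three properties, with $H$ given by (\ref{H}). So we only have to check that the required values of $H$ occur.

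For $\tau=\tau_0$ we have $\eta>0$. As in Corollary \ref{critical}, the mean curvature takes every value in an interval $(1,h)$ when $\eps$ runs over $(0,\eps_1]$.

Next, $\eta(\tau_1,0)<0$ by Proposition \ref{existence}. Hence, for small $\eps>0$,
$$
\eta(\tau_1,\eps)<0<\eta(\tau_0,\eps).
$$
By continuity, $\eta(\tau,\eps)=0$ for some $\tau\in(\tau_0,\tau_1)$, and then $\Sigma_{\tau,\eps}$ has $H=1$.
\qed

\begin{remark}
When $H>1$, the restriction to a neighborhood of $D$ cannot be dropped. The complement of $D$ contains arbitrarily large balls, and $A-nHV$ is negative on such balls. Note also that these hypersurfaces are unstable in the quotient $M$: we have $|S|^2\ge nH^2>n$, so $Q$ is negative on constants. Accordingly, the fields $Y$ and $X$ are not invariant under the group.
\end{remark}

\section{Some direct consequences}

\subsection{Hypersurfaces of finite topology}
We say that a manifold has {\em finite topology} if it is homeomorphic to the interior of a compact manifold with boundary. Hong's theorem \cite{Ho} asserts that a complete non-compact hypersurface of $\HH^4$ with constant mean curvature, finite index and finite topology has $H\le1$. The examples of Theorem \ref{main} are simply connected and have bounded curvature, so neither of these two conditions can replace finite topology in that statement. Altogether, the situation is the following.

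\begin{corollary}\label{finite}
Let $n\ge2$. The space $\HH^{n+1}$ contains a complete non-compact stable hypersurface of constant mean curvature $H>1$ if and only if $n\ge3$. It contains one with finite topology if and only if $n\ge4$.
\end{corollary}

\pf
The non-existence statements are the theorems of da Silveira \cite{Si} for $n=2$ and of Hong \cite{Ho} for $n=3$. Theorem \ref{main} gives existence for all $n\ge3$. For $n=5$, Corollary \ref{critical} applied to the group of Example \ref{qf} gives hypersurfaces homeomorphic to ${\mathbb R}^2\times\Sp^3$. For $n=4$ and $n\ge6$ we can use Example \ref{tubes}.
\qed

\subsection{Unbounded isoperimetric domains}
Let us call a smooth domain {\em locally isoperimetric} if no compactly supported perturbation preserving the volume decreases the area of its boundary. Horoballs have this property. Since a minimizer of $A-nV$ is locally isoperimetric, the case $H=1$ of Theorem \ref{main} gives

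\begin{corollary}
For every $n\ge3$, the space $\HH^{n+1}$ contains a locally isoperimetric domain whose boundary is connected, has constant mean curvature $1$ and has infinitely many ends.
\end{corollary}

\begin{remark}
Our argument is perturbative and gives no explicit value for $h_n$. By Theorem \ref{main} and \cite{D}, the supremum of the mean curvatures of the complete non-compact stable hypersurfaces of constant mean curvature in $\HH^4$ lies in the interval $\big(1,\sqrt{64/63}\,\big]$. We do not determine this number. The construction says nothing about do Carmo's original question in the Euclidean space.
\end{remark}

\end{document}
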